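\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Sf}{\mathsf{S}}
\newcommand{\Df}{\mathsf{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Attractive Coulomb Mean-Field Convergence]{Mean-Field Convergence of Systems of Particles with Attractive Coulomb Interactions through Collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ point masses in $\R^3$ which move without inertia under the attractive Coulomb force and stick together when they collide. We prove that their empirical measure converges to the solution of the Newtonian aggregation equation up to the blow-up time of that solution. The initial positions may be sampled independently from any compactly supported H\"older density. No cutoff, noise or separation of the particles is required, and the rate $N^{-1/3+\eta}$ in Wasserstein distance is optimal up to the arbitrarily small $\eta>0$. For densities that are only bounded, we obtain convergence for short times in $\R^3$, and for the whole lifespan in $\R^2$ and for sub-Coulomb forces. The proof adapts a mollification argument of Rosenzweig. In place of energy bounds, which are unavailable for attractive forces, it uses a variational clustering of the particles.
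\end{abstract}

\maketitle

\section{Introduction}

\subsection{Attractive Coulomb systems}
This article concerns $N$ equal point masses in $\R^d$, $d\geq2$, which obey
\begin{equation}\label{eq:sys}
\dot x_i(t)=\frac1N\sum_{j=1}^N K_N(x_i(t)-x_j(t)),\qquad x_i(0)=x_i^0,\qquad i\in\{1,\dots,N\}.
\end{equation}
The force of interest is $K_N=K$, where
\begin{equation}\label{eq:K}
K(x):=-c_d\frac{x}{|x|^{\gamma+1}},\qquad K(0):=0,\qquad c_d:=|\mathbb S^{d-1}|^{-1},\qquad 1\le\gamma\le d-1.
\end{equation}
The exponent $\gamma=d-1$ gives the attractive Coulomb (or Newtonian) force, for which $\nabla\cdot K=-\delta_0$. Smaller exponents are called sub-Coulomb. We also allow any softening below the interparticle distance. That is, $K_N(x)=\vartheta_N(|x|)K(x)$, where $\vartheta_N:(0,\infty)\to[0,1]$ is locally Lipschitz and $\vartheta_N(r)=1$ for $r\ge N^{-1/d}$. No estimate below depends on $\vartheta_N$.

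Without softening, particles collide. In the Coulomb case, an isolated pair at distance $r$ meets after a time comparable to $Nr^d$. This time is of order one at the typical spacing $N^{-1/d}$, and of order $N^{-1}$ for the closest pair of an independent sample. We continue the motion by the usual rule that colliding particles stick together. A \emph{sticky solution} is a continuous curve $(x_i(t))_{i=1}^N$, $t\ge0$, such that the set of pairs $(i,j)$ with $x_i(t)=x_j(t)$ is nondecreasing in $t$, and such that \eqref{eq:sys} holds except at the finitely many times when this set changes. There is exactly one sticky solution for each initial configuration (Lemma \ref{lem:sticky}). If $K_N$ is Lipschitz, it is the classical solution.

The continuum counterpart of \eqref{eq:sys} is the aggregation equation
\begin{equation}\label{eq:pde}
\p_t\rho+\nabla\cdot(u\rho)=0,\qquad u=K*\rho,\qquad \rho|_{t=0}=\rho^0.
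\end{equation}
In the Coulomb case it describes overdamped gravitational collapse, and it is the Keller--Segel model without diffusion. Bertozzi, Laurent and L\'eger \cite{BLL} proved the following for this case. A bounded, compactly supported probability density $\rho^0$ launches a unique solution which is bounded and compactly supported on $[0,T]$ for every $T<T_*:=\|\rho^0\|_{L^\infty}^{-1}$. Along the flow $X_t$ of $u$, it is given by
\begin{equation}\label{eq:riccati}
\rho(t,X_t(a))=\frac{\rho^0(a)}{1-t\rho^0(a)}.
\end{equation}
In particular, the solution blows up at $T_*$. The mean-field problem is to show that the empirical measure
\[
\mu_N(t):=\frac1N\sum_{i=1}^N\delta_{x_i(t)}
\]
converges to $\rho(t)$ for $t<T_*$, above all when the $x_i^0$ are independent with law $\rho^0$.

\subsection{Prior results}
For semiconvex potentials, whose forces are locally bounded, mean-field convergence through collisions follows from the gradient-flow theory of Carrillo, Di Francesco, Figalli, Laurent and Slep\v{c}ev \cite{CDFLS}. The one-dimensional Coulomb force is treated in \cite{BCDP}. For unbounded forces, Hauray \cite{Hauray} and Carrillo, Choi and Hauray \cite{CCH} control the minimal distance between particles. They obtain convergence for $\gamma<d-1$ from well-separated configurations, and for $\gamma<\frac d2-1$ from independent ones. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} allows collisions, but for the kernels \eqref{eq:K} it also requires $\gamma<\frac d2-1$. In three dimensions this means $\gamma<\frac12$, whereas the Coulomb exponent is $2$.

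The modulated-energy method of Duerinckx \cite{Due} and Serfaty \cite{Ser} (see also \cite{NRS}) reaches and exceeds the Coulomb singularity for repulsive and conservative flows. Rosenzweig \cite{R2d,R3d} introduced a mollification argument which extends it to conservative Coulomb systems with merely bounded limiting density. His result holds for all times if $d=2$ and for short times if $d\geq3$. Repulsive Coulomb flows at bounded density are treated in \cite{JQWZ}. These arguments do not apply to \eqref{eq:sys}. The energy dissipation enters with the wrong sign, and the modulated energy diverges at each collision.

In the plane, $|x||K(x)|$ is bounded, so the symmetrized weak formulation of \eqref{eq:pde} has a bounded kernel. This underlies Poupaud's measure solutions \cite{Pou} and the results on Keller--Segel particles with Brownian noise \cite{FJ,BJW}. This boundedness is lost in three dimensions.

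The closest work is probably the recent preprint of Nguyen and Serfaty \cite{NS}, which we know only at second hand. As we understand it, it measures $\mu_N-\rho$ by mollification at many scales and permits attractive forces. It covers the whole lifespan for sub-Coulomb and planar Coulomb forces under conditions on the initial configuration, while for the Coulomb force in $d\geq3$ it is restricted to short times preceding collisions. The distance used below is of the same kind, and we claim no originality for that choice.

To our knowledge, convergence for the attractive Coulomb force in $\R^3$ has not been proved up to the blow-up time for any general class of data, nor on any fixed time interval for independent data.

\subsection{Overview of main results}
We prove both of these statements. To formulate them, fix $\theta\in(0,1]$. For $\phi\in C_c^2(\R^d)$ and $\ep>0$, set
\begin{equation}\label{eq:norm}
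\|\phi\|_\ep:=\|\phi\|_{L^1}+[\phi]_\theta+\int_{\R^d}\sup_{\Bb(x,\ep)}\big(\ep^{1-\theta}|\nabla\phi|+\ep^{2-\theta}|\nabla^2\phi|\big)\,dx,
\end{equation}
where $[\phi]_1:=\|\nabla\phi\|_{L^1}$ and, for $\theta<1$,
\[
[\phi]_\theta:=\iint\frac{|\phi(x)-\phi(y)|}{|x-y|^{d+\theta}}\,dx\,dy.
\]
For a finite signed measure $\nu$, let $\Df_\ep(\nu):=\sup\{\int\phi\,d\nu:\|\phi\|_\ep\le1\}$. This is a $C^{-\theta}$ norm which ignores lengths below $\ep$. The \emph{discrepancy scale} is
\begin{equation}\label{eq:S}
\Sf(\mu_N,\rho):=\inf\big\{\ep\in[2N^{-1/d},\tfrac12]:\Df_\ep(\mu_N-\rho)\le\ep^\theta\big\},
\end{equation}
with the value $1$ if the set is empty. It is comparable to standard distances: by Lemma \ref{lem:coer},
\begin{equation}\label{eq:compare}
W_1(\mu_N,\rho)\le C\,\Sf(\mu_N,\rho)^\theta,\qquad \Sf(\mu_N,\rho)\le C\big(N^{-1/d}+W_\infty(\mu_N,\rho)\big).
\end{equation}
We write $C^{1-\theta}$ for the space of bounded H\"older functions on $\R^d$ if $\theta<1$, and for $L^\infty(\R^d)$ if $\theta=1$.

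\begin{thm}[Main result I]\label{thm:main}
Let $\rho\in L^\infty([0,T];C^{1-\theta})$ be a weak solution of \eqref{eq:pde} whose values are probability densities supported in $\Bb(0,R_0)$, $R_0\geq1$. Let $(x_i)_{i=1}^N$ be a sticky solution of \eqref{eq:sys} with all $x_i^0\in\Bb(0,R_0)$, and write $\Sf(t):=\Sf(\mu_N(t),\rho(t))$. There is a constant $C$, depending only on $d,\gamma,\theta,R_0$ and $\|\rho\|_{L^\infty([0,T];C^{1-\theta})}$, such that the following hold for $t\in[0,T]$.
\begin{enumerate}[\rm(i)]
\item If $d=3$, $\gamma=2$ and $\theta<1$, then
\[
N\Sf(t)^3\le C\big(N\Sf(0)^3\big)^{e^{Ct}}.
\]
\item If $d=3$, $\gamma=2$ and $\theta=1$, then $\Sf(t)\le CN^{Ct}\,\Sf(0)$.
\item If $d=2$, $\gamma=1$ and $\theta=1$, then $\Sf(t)\le C\,\Sf(0)^{e^{-Ct}}$.
\item If $\gamma<d-1$ and $\theta=1$, then $\Sf(t)\le Ce^{Ct}\Sf(0)$, provided the right-hand side is at most $N^{\beta-1/d}$. Here $\beta>0$ depends only on $d$ and $\gamma$.
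\end{enumerate}
\end{thm}

The theorem is deterministic. Its hypotheses place no restriction on how close the particles are to each other. For independent data it gives the following.

\begin{cor}[Main result II]\label{cor:main}
Let $\rho^0$ be a bounded, compactly supported probability density, and let $x_1^0,\dots,x_N^0$ be independent with law $\rho^0$. Each of the following holds with probability at least $1-N^{-10}$ once $N$ is large enough.
\begin{enumerate}[\rm(i)]
\item If $d=3$, $\gamma=2$ and $\rho^0$ is H\"older continuous on $\R^3$, then for any given $T<T_*$ and $\eta>0$,
\[
\sup_{0\le t\le T}W_1(\mu_N(t),\rho(t))\le N^{-\frac13+\eta}.
\]
\item If $d=3$ and $\gamma=2$, then the same supremum is at most $N^{-1/4}$ for some $T=T(\rho^0)>0$.
\item If $d=2$, $\gamma=1$ and $T<T_*$, then it is at most $N^{-\alpha}$ for some $\alpha=\alpha(T,\rho^0)>0$.
\item If $\gamma<d-1$ and \eqref{eq:pde} has a bounded, compactly supported solution on $[0,T]$, then it is at most $CN^{-1/d}(\ln N)^3$.
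\end{enumerate}
\end{cor}

\begin{remark}
The exponent $\frac13$ in (i) is optimal, since a measure with at most $N$ atoms lies at $W_1$ distance at least $cN^{-1/3}$ from a given bounded density on $\R^3$. As the particles are exchangeable, the corollary also gives propagation of chaos \cite[Proposition I.2.2]{Szn}.
\end{remark}

\begin{remark}
By \eqref{eq:compare}, convergence up to the blow-up time in $\R^3$ holds for H\"older densities whenever $W_\infty(\mu_N(0),\rho^0)\le N^{-1/3+o(1)}$. This includes smooth kernels softened at any length $o(N^{-1/3})$, for which no collision rule is needed.
\end{remark}

\begin{remark}\label{rem:open}
Two cases are not settled here. One is the whole lifespan for merely bounded densities in $\R^3$. The other is the Coulomb force in $d\geq4$. There, for H\"older densities, Lemma \ref{lem:step} gives control only up to a time of order $(N\Sf(0)^d)^{3-d}$. This suffices for short times if $\Sf(0)=O(N^{-1/d})$, but not for independent data. Remark \ref{rem:ring} exhibits the obstruction.
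\end{remark}

\subsection{Road map of proofs}
We follow the scheme of \cite{R2d,R3d}. The velocity field is mollified at a length $\ep$, pairs of particles are divided into far and close ones, and the close pairs are allowed to cost a logarithm. Part (ii) of Theorem \ref{thm:main} has the same $N^{Ct}$ form as the main estimate of \cite{R3d}. Letting $\ep$ increase with time, as in \cite{R2d}, produces the Osgood-type bounds (i) and (iii).

Far pairs generate a smooth velocity field, which we handle by transporting test functions. After the symmetrization of Delort and Schochet \cite{Del,Sch}, close pairs contribute at most $\nabla^2\phi$ integrated against the \emph{stress}
\[
\frac1{N^2}\sum_{0<|x_i-x_j|\le\ep}|x_i-x_j|\,|K_N(x_i-x_j)|\,\delta_{x_i}.
\]
In \cite{R3d}, the analogous sum is controlled by the modulated energy and a lower bound on the minimal distance. Neither is available here. For $\gamma>1$ the stress is unbounded near every collision, so only its time integral can be estimated.

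For an isolated group of particles, the virial identity does this: the time integral of the stress equals the loss of moment of inertia. Our groups are not isolated, and they keep changing. The new idea is to choose them at each instant by maximizing a functional which penalizes moment of inertia and rewards the square of the size of each group. The maximum $\Cc(t)$ is small, and collapse inside a group increases it. Maximality also forces the groups apart: the $p$-th outermost member of a group and the $q$-th nearest outsider are separated by a distance which grows with $p+q$. In $\R^3$, the force between groups is then bounded by a sum of the type $\sum_{p,q\le n}(p+q)^{-2}\sim\ln n$, where $n\sim N\ep^3$ counts the particles in a ball of radius $\ep$. The loss is thus $\ln(N\ep^3)$ rather than $\ln N$, and this is why we can reach the blow-up time.

The functional is a weighted $k$-means objective with a size reward, and its optimal groups are described by power functions as in \cite{Aur}. It plays the role that the ball construction \cite{Jer,San} plays for Ginzburg--Landau vortices.

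\subsection{Organization of article}
Section \ref{sec:pre} fixes notation and proves two preliminary lemmas. Section \ref{sec:dist} studies the distance $\Df_\ep$. Section \ref{sec:key} proves the stress estimate, Proposition \ref{prop:key}, and can be read on its own. Section \ref{sec:main} deduces Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic Notation}
We write $x_{ij}:=x_i-x_j$ and $\langle z\rangle:=(1+|z|^2)^{1/2}$. Closed balls are denoted by $\Bb(x,r)$, and $|G|$ is the cardinality of a finite set $G$. The letters $C$ and $c$ denote positive constants which may change from line to line. In Section \ref{sec:key} they depend only on $d$ and $\gamma$. Elsewhere they may depend on the quantities listed in Theorem \ref{thm:main}. For $n\geq2$, we set
\begin{equation}\label{eq:Theta}
\Theta(n):=\begin{cases}1,&\gamma<2,\\ \ln n,&\gamma=2,\\ n^{\gamma-2},&\gamma>2,\end{cases}
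\qquad\text{so that}\qquad n^{\gamma-1}\sum_{1\le k\le2n}k^{1-\gamma}\le Cn\,\Theta(n).
\end{equation}
A weak solution of \eqref{eq:pde} is a weakly continuous curve of probability densities satisfying
\[
\int\phi(t)\rho(t)-\int\phi(s)\rho(s)=\int_s^t\!\!\int(\p_t\phi+u\cdot\nabla\phi)\rho
\]
for all $s<t$ and all $C^1$ functions $\phi$ of time and space.

\subsection{Harmonic Analysis}
We need one standard duality estimate, whose proof we include.

\begin{lemma}\label{lem:dual}
For $\phi\in C_c^2(\R^d)$ and a vector field $g\in C^{1-\theta}$,
\[
\Big|\int\nabla\phi\cdot g\,dx\Big|\le C[\phi]_\theta\|g\|_{C^{1-\theta}}.
\]
\end{lemma}
\begin{proof}
This is clear if $\theta=1$. If $\theta<1$, let $\zeta_r$ be a standard mollifier supported in $\Bb(0,r)$, and set $F(r):=\int(\phi*\nabla\zeta_r)\cdot(g*\zeta_r)$. Then $F(0+)=\int\nabla\phi\cdot g$, and $|F(r)|\le Cr^{-1}\|\phi\|_{L^1}\|g\|_{L^\infty}\to0$ as $r\to\infty$. Integrating by parts in one term gives
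\[
F'(r)=-\int(\phi*\p_r\zeta_r)\,\nabla\cdot(g*\zeta_r)+\int(\phi*\nabla\zeta_r)\cdot(g*\p_r\zeta_r).
\]
The kernels $\p_r\zeta_r$ and $\nabla\zeta_r$ have mean zero and are $O(r^{-d-1})$. Hence
\[
|F'(r)|\le C\|g\|_{C^{1-\theta}}\,r^{-d-1-\theta}\int_{|z|\le r}\|\phi(\cdot-z)-\phi\|_{L^1}\,dz.
\]
Integration over $r\in(0,\infty)$ gives the claim.
\end{proof}

\subsection{Sticky Solutions}

\begin{lemma}\label{lem:sticky}
Every initial configuration launches a unique global sticky solution. It remains in each closed ball that contains the initial configuration.
\end{lemma}
\begin{proof}
The distinct positions solve an ODE which is locally Lipschitz as long as they remain distinct. Let $[0,\tau)$ be its maximal interval of existence. If $\phi$ is convex and $C^1$, then
\[
\frac{d}{dt}\sum_i\phi(x_i)=\frac1{2N}\sum_{i,j}\big(\nabla\phi(x_i)-\nabla\phi(x_j)\big)\cdot K_N(x_{ij})\le0.
\]
Taking for $\phi$ the squared distance to a ball shows that the particles stay in it.

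Suppose $\tau<\infty$. Then $\int\phi\,d\mu_N(t)$ converges as $t\uparrow\tau$ for every convex $C^1$ function $\phi$. It therefore converges for every $\phi\in C_c^2$, which is a difference of two such functions. So $\mu_N(t)$ has a weak limit, and the curve $(x_i(t))_i$ has only finitely many limit points as $t\uparrow\tau$. The set of limit points of a bounded continuous curve is connected, so the curve converges. By maximality, two distinct positions have the same limit. We merge them and restart. This can happen at most $N-1$ times.
\end{proof}

\section{The Modulated Distance}\label{sec:dist}
In this section, $\mu_N$ is an empirical measure of $N$ points and $\rho$ is a bounded probability density, both supported in $\Bb(0,R_0)$. We take $0<\ep\le\frac12$.

\subsection{Setup}
The norm $\|\phi\|_\ep$ is nondecreasing in $\ep$, so $\Df_\ep$ is nonincreasing in $\ep$. Covering a ball of radius $k\ep$ by balls of radius $\ep$ shows that
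\begin{equation}\label{eq:enlarge}
\int\sup_{\Bb(x,k\ep)}|F|\,dx\le C_k\int\sup_{\Bb(x,\ep)}|F|\,dx.
\end{equation}

\begin{lemma}\label{lem:test}
Let $\phi\in C_c^2(\R^d)$.
\begin{enumerate}[\rm(a)]
\item We have $\|\nabla\phi\|_{L^\infty}\le C\ep^{\theta-1-d}\|\phi\|_\ep$.
\item If $\phi$ is supported in a ball of radius $R\in[\ep,8R_0]$ and $|\nabla^k\phi|\le R^{-k}$ for $k=0,1,2$, then $\|\phi\|_\ep\le CR^{d-\theta}$.
\item If $\Psi$ is a $C^2$ diffeomorphism of $\R^d$ with $|\nabla\Psi|,|\nabla(\Psi^{-1})|\le3$ and $|\nabla^2\Psi|\le27/\ep$, then $\|\phi\circ\Psi\|_\ep\le C_0\|\phi\|_\ep$, where $C_0\geq1$ depends only on $d$ and $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), note that $\sup_{\Bb(x,\ep)}|\nabla\phi|\ge|\nabla\phi(y)|$ for all $x\in\Bb(y,\ep)$.

For (b), the first term of \eqref{eq:norm} is $O(R^d)$, and the second is $O(R^{d-\theta})$ by scaling. The third is at most $CR^d(\ep^{1-\theta}R^{-1}+\ep^{2-\theta}R^{-2})\le CR^{d-\theta}$.

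For (c), the first two terms are handled by a change of variables. For the third, we also use \eqref{eq:enlarge} and the pointwise bounds
\begin{equation}\label{eq:chain}
|\nabla(\phi\circ\Psi)|\le3|\nabla\phi|\circ\Psi,\qquad|\nabla^2(\phi\circ\Psi)|\le C\big(|\nabla^2\phi|+\ep^{-1}|\nabla\phi|\big)\circ\Psi.\qedhere
\end{equation}
\end{proof}

\subsection{Counting Lemma}

\begin{lemma}\label{lem:count}
There is $C_1\geq1$ such that, if $\Df_\ep(\mu_N-\rho)\le A\ep^\theta$ with $A\geq1$, then $\mu_N(\Bb(x,2\ep))\le C_1A\ep^d$ for every $x$.
\end{lemma}
\begin{proof}
Take a standard cutoff $0\le\phi\le1$ which equals $1$ on $\Bb(x,2\ep)$ and is supported in $\Bb(x,4\ep)$. By Lemma \ref{lem:test}(b), $\int\phi\,d\mu_N\le C\|\rho\|_{L^\infty}\ep^d+CA\ep^\theta\ep^{d-\theta}$.
\end{proof}

\subsection{Coerciveness of the Distance}

\begin{lemma}\label{lem:coer}
The inequalities \eqref{eq:compare} hold.
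\end{lemma}
\begin{proof}
Suppose that $\Df_\ep(\mu_N-\rho)\le\ep^\theta$, and let $\psi$ be $1$-Lipschitz with $\psi(0)=0$. Let $\phi$ be the mollification of $\psi$ at length $\ep$, multiplied by a fixed cutoff equal to $1$ on $\Bb(0,R_0)$. Then $|\phi-\psi|\le\ep$ on that ball and $\|\phi\|_\ep\le C$. Hence $\int\psi\,d(\mu_N-\rho)\le2\ep+C\ep^\theta$. This gives the first inequality, which is trivial if $\Sf=1$.

For the second, let $w:=W_\infty(\mu_N,\rho)$ and $\ep:=\max\{2N^{-1/d},(1+\|\rho\|_{L^\infty})w\}$. If $\ep>\frac12$, then $\Sf\le2\ep$. Otherwise, an optimal coupling gives
\[
\Big|\int\phi\,d(\mu_N-\rho)\Big|\le w\int\sup_{\Bb(y,\ep)}|\nabla\phi|\,\rho(y)\,dy\le w\|\rho\|_{L^\infty}\ep^{\theta-1}\|\phi\|_\ep\le\ep^\theta\|\phi\|_\ep,
\]
so that $\Sf\le\ep$.
\end{proof}

\begin{lemma}\label{lem:iid}
If the $N$ points are independent with law $\rho$ and $N$ is large, then with probability at least $1-N^{-10}$,
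\[
\Sf(\mu_N,\rho)\le N^{-1/d}(\ln N)^3.
\]
\end{lemma}
\begin{proof}
Let $\nu:=\mu_N-\rho$ and $\ep:=N^{-1/d}(\ln N)^3$. Let $w$ be the power of two in $[\ep/\ln N,2\ep/\ln N)$, so that $Nw^d\geq(\ln N)^4$. At most $CN$ dyadic cubes $Q$ of side $R\in[w,1]$ meet $\Bb(0,R_0)$. By Bernstein's inequality and a union bound, with the stated probability all of them satisfy
\begin{equation}\label{eq:bern}
|\nu(Q)|\le CR^d\Big(\frac{\ln N}{NR^d}\Big)^{1/2}.
\end{equation}
In particular, $\mu_N(Q)\le CR^d$.

Let $\|\phi\|_\ep\le1$, and let $E_R\phi$ be the function obtained by averaging $\phi$ over each dyadic cube of side $R$. Write
\[
\phi=(\phi-E_w\phi)+\sum_{w\le R<1}(E_R\phi-E_{2R}\phi)+E_1\phi,
\]
where $R$ runs over powers of two. On a cube $Q$ of side $w$, we have $|\phi-E_w\phi|\le Cw\sup_Q|\nabla\phi|$ and $|\nu|(Q)\le Cw^d$. So the first term contributes at most $Cw\ep^{\theta-1}\le C\ep^\theta/\ln N$ to $\int\phi\,d\nu$.

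Each remaining term is constant on the cubes of some side $R\in[w,1]$ and has $L^1$ norm at most $CR^\theta$. Indeed, $\|E_1\phi\|_{L^1}\le1$, and $\|\phi-E_R\phi\|_{L^1}\le CR^\theta[\phi]_\theta$ by the Poincar\'e inequality. By \eqref{eq:bern} and $\theta\le d/2$, each such term contributes at most
\[
CR^\theta\Big(\frac{\ln N}{NR^d}\Big)^{1/2}\le Cw^\theta(\ln N)^{-3/2}.
\]
There are $O(\ln N)$ of them. Hence $\Df_\ep(\nu)\le C\ep^\theta(\ln N)^{-1/2}\le\ep^\theta$ for large $N$.
\end{proof}

\section{Key Proposition}\label{sec:key}
Fix $\ep>0$ and a compact time interval $I$ of length $|I|$. Let $b:I\times\R^d\to\R^d$ be continuous, and $\Lambda$-Lipschitz in space. Let $a:\R^d\to\R$ be even and continuous away from the origin, with
\begin{equation}\label{eq:a}
a(0)=0,\qquad0\le a(x)\le c_d|x|^{-\gamma-1}\one_{|x|\le\ep}\quad(x\neq0).
\end{equation}
We consider continuous curves $x_1,\dots,x_N$ on $I$. We assume that after finitely many times are removed from $I$, the set $\{(i,j):x_i=x_j\}$ is constant on each remaining interval, and that on these intervals
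\begin{equation}\label{eq:split}
\dot x_i=b(t,x_i)-\frac1N\sum_ja_{ij}x_{ij},\qquad a_{ij}:=a(x_{ij}).
\end{equation}
The stress is the nonnegative measure
\[
\Sigma_t:=\frac1{N^2}\sum_{i,j}a_{ij}|x_{ij}|^2\,\delta_{x_i(t)}.
\]

\begin{prop}\label{prop:key}
Let $n\geq2$. Assume that at every time in $I$, each closed ball of radius $2\ep$ contains $x_i$ for at most $n$ indices $i$. Then for every $\delta\in(0,1]$ and every solution $y$ of $\dot y=b(t,y)$,
\begin{equation}\label{eq:key}
\int_I\Sigma_t\big(\Bb(y(t),\ep)\big)\,dt\le C\,\frac nN\Big[\delta^2\ep^2\big(1+\Lambda|I|\big)+|I|\,\frac nN\,(\delta\ep)^{1-\gamma}\,\Theta(n)\Big].
\end{equation}
The constant $C$ depends only on $d$ and $\gamma$.
\end{prop}

The proof has five steps:
\begin{enumerate}[(S1)]
\item Clustering,
\item Separation,
\item Analysis of Cross Terms,
\item Differentiation,
\item Conclusion.
\end{enumerate}

\subsection{Step 1: Clustering}
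Set
\[
\kappa:=\frac{\delta^2\ep^2}{n},\qquad\om(t,x):=\Big\langle\frac{x-y(t)}{\ep}\Big\rangle^{-d-1}
\providecommand{\om}{\omega}
\]
for the size reward and the localizing weight $\omega$. The weight has three properties:
\begin{gather}
\omega(t,x)\le C\omega(t,x')\quad\text{if }|x-x'|\le3\ep,\label{eq:w1}\\
|(\p_t+b\cdot\nabla)\omega|\le(d+1)\Lambda\omega,\label{eq:w2}\\
\sum_i\omega(t,x_i(t))\le Cn.\label{eq:w3}
\end{gather}
The second follows from $|b(t,x)-b(t,y(t))|\le\Lambda|x-y(t)|$. The third follows by summing over a lattice of balls of radius $2\ep$.

A \emph{clustering} is a family of disjoint nonempty sets $G\subset\{1,\dots,N\}$, called groups, with $|G|\le n$, together with a center $c_G\in\R^d$ for each group. Its value at time $t$ is
\begin{equation}\label{eq:V}
V:=\sum_G\omega_G\Big(\frac\kappa2|G|^2-\sum_{i\in G}|x_i(t)-c_G|^2\Big),\qquad\omega_G:=\omega(t,c_G).
\end{equation}
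Let $\Cc(t)$ be the supremum of $V$ over all clusterings. The empty clustering is allowed, so $\Cc\geq0$.

A group contributes a positive amount only if its center is within $\ep$ of a particle, and the other groups can be discarded. So we may restrict the centers to a compact set independent of $t\in I$. Hence the supremum is attained and $\Cc$ is continuous on $I$.

Until the end of Step 3, we fix $t$ and a maximizing clustering. Define
\[
r_G:=(\kappa|G|)^{1/2}\le\delta\ep,\qquad\pi_G(x):=\omega_G\big(r_G^2-|x-c_G|^2\big).
\]
Suppose we keep the centers fixed and move some indices out of their groups, either into other groups or into no group. Let $\Delta_G$ be the resulting change in $|G|$, and put $\pi:=0$ for ``no group''. Expanding the square in \eqref{eq:V}, we see that $V$ changes by exactly
\[
\sum_{i\text{ moved}}(\pi_{\rm new}-\pi_{\rm old})(x_i)+\frac\kappa2\sum_G\omega_G\Delta_G^2.
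\]
Provided that no new group has more than $n$ elements, maximality therefore gives
\begin{equation}\label{eq:exch}
\sum_{i\text{ moved}}(\pi_{\rm old}-\pi_{\rm new})(x_i)\ge\frac\kappa2\sum_G\omega_G\Delta_G^2.
\end{equation}

\begin{lemma}\label{lem:cover}
Every index $i$ belongs to a group $G(i)$, and $|x_i-c_{G(i)}|\le r_{G(i)}$. Moreover,
\begin{equation}\label{eq:Cbound}
\sum_G\omega_G|G|\le Cn,\qquad0\le\Cc(t)\le C\delta^2\ep^2n.
\end{equation}
\end{lemma}
\begin{proof}
If $i$ belonged to no group, then adding the group $\{i\}$ with center $x_i$ would increase $V$. Removing $i$ from its group $G$ in \eqref{eq:exch} shows that $\pi_G(x_i)>0$, that is, $|x_i-c_G|<r_G$. The first bound in \eqref{eq:Cbound} now follows from \eqref{eq:w1} and \eqref{eq:w3}. The second follows from the first, since $\kappa|G|\le\delta^2\ep^2$.
\end{proof}

Each group thus lies within $\ep$ of its center. Consequently, \eqref{eq:exch} applies to every move in which each transferred particle lies within $2\ep$ of its new center. Indeed, each new group is then contained in a ball of radius $2\ep$, so it has at most $n$ elements.

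\subsection{Step 2: Separation}
For a group $G$, let
\[
P_G:=\big\{(i,j):\ i\in G,\ j\notin G,\ |G(j)|\le|G|,\ |x_{ij}|\le\ep\big\}.
\]

\begin{lemma}\label{lem:sep}
There are injective maps $i\mapsto p(i)\in\mathbb N\cap[1,|G|]$ and $j\mapsto q(j)\in\mathbb N\cap[1,n]$, defined on the first and second entries of the pairs in $P_G$, such that
\begin{equation}\label{eq:sep}
|x_{ij}|\big(r_G+|x_{ij}|\big)\ge c\,\kappa\big(p(i)+q(j)\big)\qquad\text{for all }(i,j)\in P_G.
\end{equation}
\end{lemma}
\begin{proof}
Consider the indices $j\notin G$ with $|x_j-c_G|\le2\ep$. There are at most $n$ of them. Arrange them in increasing order of
\[
g_{\rm out}(j):=(\pi_{G(j)}-\pi_G)(x_j),
\]
breaking ties arbitrarily, and let $q(j)$ be the rank of $j$. Move the first $q(j)$ of them into $G$. The left side of \eqref{eq:exch} is at most $q(j)g_{\rm out}(j)$, and the right side is at least $\frac\kappa2\omega_Gq(j)^2$. Hence
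\begin{equation}\label{eq:gout}
g_{\rm out}(j)\ge\tfrac\kappa2\,\omega_G\,q(j).
\end{equation}

Next, consider the indices $i\in G$ for which some group $G'\ne G$ satisfies $|x_i-c_{G'}|\le2\ep$. Let $g_{\rm in}(i)$ be the minimum of $(\pi_G-\pi_{G'})(x_i)$ over all such $G'$. Arrange these indices in increasing order of $g_{\rm in}$, and let $p(i)$ be the rank of $i$. Move each of the first $p(i)$ of them into a group attaining its minimum. In the same way, \eqref{eq:exch} gives
\begin{equation}\label{eq:gin}
g_{\rm in}(i)\ge\tfrac\kappa2\,\omega_G\,p(i).
\end{equation}

Now let $(i,j)\in P_G$ and $G':=G(j)$. By Lemma \ref{lem:cover}, $|x_j-c_G|\le2\ep$ and $|x_i-c_{G'}|\le2\ep$, so both ranks are defined. Also $r_{G'}\le r_G$, and $\omega_{G'}\le C\omega_G$ because $|c_G-c_{G'}|\le3\ep$. On the segment from $x_i$ to $x_j$, we therefore have $|\nabla\pi_G|+|\nabla\pi_{G'}|\le C\omega_G(r_G+|x_{ij}|)$. It follows that
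\[
g_{\rm in}(i)+g_{\rm out}(j)\le(\pi_G-\pi_{G'})(x_i)-(\pi_G-\pi_{G'})(x_j)\le C\omega_G|x_{ij}|\big(r_G+|x_{ij}|\big).
\]
Combining this with \eqref{eq:gout} and \eqref{eq:gin} proves \eqref{eq:sep}.
\end{proof}

\subsection{Step 3: Cross Terms}
By \eqref{eq:sep}, $x_i\neq x_j$ for all $(i,j)\in P_G$.

\begin{lemma}\label{lem:cross}
For every group $G$,
\[
\sum_{(i,j)\in P_G}\frac{r_G+|x_{ij}|}{|x_{ij}|^\gamma}\le C|G|\,(\delta\ep)^{1-\gamma}\,n\,\Theta(n).
\]
\end{lemma}
\begin{proof}
Write $m:=|G|$ and $k:=p(i)+q(j)\le2n$. Since $\kappa=r_G^2/m$, inequality \eqref{eq:sep} says that $s:=|x_{ij}|/r_G$ satisfies $s(1+s)\geq ck/m$. Hence $s\geq c\min\{k/m,(k/m)^{1/2}\}$.

The summand equals $r_G^{1-\gamma}(1+s)s^{-\gamma}$, which is decreasing in $s$ because $\gamma\geq1$. So it is at most $Cr_G^{1-\gamma}(m/k)^\gamma$ if $k\le m$, and at most $Cr_G^{1-\gamma}(m/k)^{(\gamma-1)/2}$ if $k>m$. By the injectivity of $p$ and $q$, each value of $k$ arises from at most $\min\{k,m\}$ pairs. The sum is therefore bounded by
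\[
Cr_G^{1-\gamma}\Big(m^\gamma\sum_{k\le m}k^{1-\gamma}+m^{\frac{\gamma+1}2}\sum_{k\le2n}k^{\frac{1-\gamma}2}\Big).
\]
We have $m^\gamma\le m^{(\gamma+1)/2}n^{(\gamma-1)/2}$, and $k^{(1-\gamma)/2}\le(2n)^{(\gamma-1)/2}k^{1-\gamma}$ for $k\le2n$. Since $r_G=\delta\ep(m/n)^{1/2}$, the last display is at most
\[
C(\delta\ep)^{1-\gamma}\,m\,n^{\gamma-1}\sum_{k\le2n}k^{1-\gamma}.
\]
The lemma follows from \eqref{eq:Theta}.
\end{proof}

\subsection{Step 4: Differentiation}

\begin{lemma}\label{lem:dini}
At every interior time $t$ of $I$ other than the finitely many removed ones,
\[
\liminf_{s\downarrow t}\frac{\Cc(s)-\Cc(t)}{s-t}\ge cN\int\omega(t,\cdot)\,d\Sigma_t-Cn\Big[\Lambda\delta^2\ep^2+\frac nN(\delta\ep)^{1-\gamma}\Theta(n)\Big].
\]
\end{lemma}
\begin{proof}
Take a maximizing clustering at time $t$. Keep its groups fixed, let its centers move by $\dot c_G=b(s,c_G)$, and let $V(s)$ be the resulting value at time $s$. Then $\Cc(s)\geq V(s)$, with equality at $s=t$. It suffices to bound $V'(t)$ from below.

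By \eqref{eq:split}, $V'(t)=\mathrm{Term}_1+\mathrm{Term}_2+\mathrm{Term}_3$, where
\begin{align*}
\mathrm{Term}_1&:=\sum_G\dot\omega_G\Big(\frac\kappa2|G|^2-\sum_{i\in G}|x_i-c_G|^2\Big),\\
\mathrm{Term}_2&:=-2\sum_G\omega_G\sum_{i\in G}(x_i-c_G)\cdot\big(b(t,x_i)-b(t,c_G)\big),\\
\mathrm{Term}_3&:=\frac2N\sum_{i,j}\omega_{G(i)}\,a_{ij}\,(x_i-c_{G(i)})\cdot x_{ij}.
\end{align*}
By \eqref{eq:w2} and Lemma \ref{lem:cover},
\[
|\mathrm{Term}_1|+|\mathrm{Term}_2|\le C\Lambda\sum_G\omega_G|G|r_G^2\le C\Lambda\delta^2\ep^2n.
\]

For pairs in the same group, symmetrizing in $(i,j)$ gives the virial identity
\[
2\sum_{i,j\in G}a_{ij}(x_i-c_G)\cdot x_{ij}=\sum_{i,j\in G}a_{ij}|x_{ij}|^2.
\]
Adding and subtracting the stress of the remaining pairs, we obtain
\[
\mathrm{Term}_3\ge\frac1N\sum_{i,j}\omega_{G(i)}a_{ij}|x_{ij}|^2-\frac1N\sum_{G(i)\ne G(j)}\omega_{G(i)}\,a_{ij}|x_{ij}|\big(2r_{G(i)}+|x_{ij}|\big).
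\]
By \eqref{eq:w1}, the first expression on the right is at least $cN\int\omega\,d\Sigma_t$. In the second, only pairs with $|x_{ij}|\le\ep$ contribute. By \eqref{eq:w1} again, a pair $(i,j)$ with $|G(i)|<|G(j)|$ contributes at most $C$ times as much as the pair $(j,i)$. Using \eqref{eq:a}, Lemma \ref{lem:cross} and \eqref{eq:Cbound}, we can therefore bound the subtracted expression by
\[
\frac CN\sum_G\omega_G\sum_{(i,j)\in P_G}\frac{r_G+|x_{ij}|}{|x_{ij}|^\gamma}\le C\frac{n^2}N(\delta\ep)^{1-\gamma}\Theta(n).\qedhere
\]
\end{proof}

\subsection{Step 5: Conclusion}
Between consecutive removed times, the right-hand side in Lemma \ref{lem:dini} is continuous in $t$. A continuous function with nonnegative lower right Dini derivative is nondecreasing, so we may integrate the inequality over compact subintervals. By the continuity of $\Cc$ and monotone convergence, we may then integrate it over all of $I$. With \eqref{eq:Cbound}, this yields
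\[
cN\int_I\!\int\omega\,d\Sigma_t\,dt\le C\delta^2\ep^2n+Cn|I|\Big[\Lambda\delta^2\ep^2+\frac nN(\delta\ep)^{1-\gamma}\Theta(n)\Big].
\]
Since $\omega\geq c$ on $\Bb(y(t),\ep)$, this proves Proposition \ref{prop:key}. \qed

\begin{remark}\label{rem:ring}
The factor $\Theta(n)$ reflects a real effect. Place $n$ particles of mass $1/N$ at the vertices of a regular polygon of radius $R$, with no other particles present. Under the force $K$,
\[
\dot R=-\frac{c_d}{N(2R)^\gamma}\sum_{k=1}^{n-1}\sin^{1-\gamma}\Big(\frac{\pi k}n\Big),
\]
and the sum is comparable to $n\Theta(n)$. In the Coulomb case with $n=NR^d$, the polygon collapses in a time comparable to $1/\Theta(n)$. This is $1/\ln n$ for $d=3$ and $n^{3-d}$ for $d\geq4$.
\end{remark}

\section{Proof of Main Results}\label{sec:main}
We work under the hypotheses of Theorem \ref{thm:main} and write $\nu_t:=\mu_N(t)-\rho(t)$. By Lemma \ref{lem:sticky}, $\nu_t$ is supported in $\Bb(0,R_0)$. Set $\sigma:=d-1-\gamma\geq0$ and
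\[
\ell(\ep):=\begin{cases}1+\ln\ep^{-1},&\sigma=0\text{ and }\theta=1,\\1,&\text{otherwise},\end{cases}
\qquad L(\ep):=\ell(\ep)+\ep^\sigma\Theta(N\ep^d).
\]
The next lemma shows that the discrepancy scale grows by at most a fixed factor in a time of order $1/L$.

\begin{lemma}\label{lem:step}
There are constants $B>1$ and $c_0>0$ with the following property. If $\ep\in[2N^{-1/d},\frac12]$ and $\Df_\ep(\nu_{t_0})\le\ep^\theta$, then
\[
\Df_\ep(\nu_t)\le(B\ep)^\theta\qquad\text{for all }t\in[t_0,t_0+c_0/L(\ep)]\cap[0,T].
\]
\end{lemma}
\begin{proof}
Let $A:=4C_0$, with $C_0$ as in Lemma \ref{lem:test}(c), and let $B:=A^{1/\theta}$. Put $h:=c_0/L(\ep)$, where $c_0$ is to be chosen. By Lemma \ref{lem:test}(a), $t\mapsto\Df_\ep(\nu_t)$ is continuous. By a continuity argument, it suffices to assume that
\begin{equation}\label{eq:boot}
\Df_\ep(\nu_s)\le A\ep^\theta\qquad\text{for all }s\in I:=[t_0,t],\quad t\le t_0+h,
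\end{equation}
and to deduce that $\Df_\ep(\nu_t)\le\frac12A\ep^\theta$. Below, constants $C$ may depend on $A$, but not on $c_0$ or on the parameter $\delta$.

\smallskip
\emph{Mollification.} Fix a smooth radial function $0\le\chi\le1$ which equals $1$ on $\Bb(0,\frac12)$ and vanishes outside $\Bb(0,1)$. Let $R$ range over $2\ep,4\ep,8\ep,\dots$, up to and including the first value that is at least $4R_0$. Define
\[
K^R(x):=\big(\chi(x/R)-\chi(2x/R)\big)K(x),\qquad K^\sharp:=\sum_RK^R,\qquad b:=K^\sharp*\mu_N.
\]
Each $K^R$ is supported in $\Bb(0,R)$ and satisfies $|\nabla^kK^R|\le C_kR^{-\gamma-k}$. Since $\ep/2\geq N^{-1/d}$, on $\Bb(0,2R_0)$ we have
\[
K_N=K^\sharp+\chi(\cdot/\ep)K_N,\qquad K=K^\sharp+\chi(\cdot/\ep)K.
\]
Thus the particles solve \eqref{eq:split}, where $a$ is defined by $-a(x)x=\chi(x/\ep)K_N(x)$ and satisfies \eqref{eq:a}.

By \eqref{eq:boot} and Lemma \ref{lem:test}(b),
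\begin{equation}\label{eq:KRnu}
\|\nabla^kK^R*\nu_s\|_{L^\infty}\le C\ep^\theta R^{\sigma+1-\theta-k},\qquad k=0,1,2.
\end{equation}
Since $\nabla^kK^R$ has mean zero for $k\geq1$ and $\rho(s)\in C^{1-\theta}$,
\[
\|\nabla^kK^R*\rho(s)\|_{L^\infty}\le CR^{\sigma+2-\theta-k},\qquad k=1,2.
\]
Summing over $R$ gives
\begin{equation}\label{eq:field}
\|\nabla b\|_{L^\infty}\le C\ell(\ep),\qquad\|\nabla^2b\|_{L^\infty}\le C\ep^{-1},\qquad\|K^\sharp*\nu_s\|_{C^{1-\theta}}\le C\ell(\ep)\ep^\theta.
\end{equation}
For the H\"older seminorm in the last bound, when $\theta<1$, we used \eqref{eq:KRnu} with $k=0,1$ and the inequality
\[
\sum_R\min\{R^{1-\theta},|x-x'|R^{-\theta}\}\le C|x-x'|^{1-\theta}.
\]

For small $c_0$, we have $h\|\nabla b\|_{L^\infty}\le1$ and $h\ep\|\nabla^2b\|_{L^\infty}\le1$. By Gr\"onwall's inequality, the flow maps $X_{s\to s'}$ of $b$, for $s,s'\in I$, then satisfy the hypotheses of Lemma \ref{lem:test}(c).

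\smallskip
\emph{Transport of test functions.} Let $\|\phi\|_\ep\le1$ and $\phi_s:=\phi\circ X_{s\to t}$. Then $(\p_s+b\cdot\nabla)\phi_s=0$ and $\|\phi_s\|_\ep\le C_0$. On the support of $\rho$, we have $u-b=-K^\sharp*\nu_s+(\chi(\cdot/\ep)K)*\rho$. Using the equations for $\mu_N$ and $\rho$ and symmetrizing, we find
\[
\int\phi\,d\nu_t=\int\phi_{t_0}\,d\nu_{t_0}+\mathrm{Term}_1+\mathrm{Term}_2+\mathrm{Term}_3,
\]
where
\begin{align*}
\mathrm{Term}_1&:=\int_I\!\int\nabla\phi_s\cdot(K^\sharp*\nu_s)\,\rho\,dx\,ds,\\
\mathrm{Term}_2&:=-\frac12\int_I\!\iint\big(\nabla\phi_s(x)-\nabla\phi_s(x')\big)\cdot K(x-x')\,\chi\Big(\frac{x-x'}\ep\Big)\rho(s,x)\rho(s,x')\,dx\,dx'\,ds,\\
\mathrm{Term}_3&:=-\frac1{2N^2}\int_I\sum_{i,j}a_{ij}\big(\nabla\phi_s(x_i)-\nabla\phi_s(x_j)\big)\cdot x_{ij}\,ds.
\end{align*}
The identity extends across the collision times because $s\mapsto\int\phi_s\,d\nu_s$ is continuous and the last integral converges absolutely, as shown below.

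The initial term is at most $C_0\ep^\theta$. By Lemma \ref{lem:dual}, \eqref{eq:field} and $\rho(s)\in C^{1-\theta}$,
\[
|\mathrm{Term}_1|\le Ch\,\ell(\ep)\ep^\theta\le Cc_0\ep^\theta.
\]
By the mean value theorem and the boundedness of $\rho$,
\[
|\mathrm{Term}_2|\le Ch\,\ep^{d+1-\gamma}\sup_{s\in I}\int\sup_{\Bb(x,\ep)}|\nabla^2\phi_s|\,dx\le Ch\,\ep^{\sigma+\theta}\le Cc_0\ep^\theta.
\]

\smallskip
\emph{Close pairs.} Define
\[
H(z):=\sup_{\Bb(z,6\ep)}\big(|\nabla^2\phi|+\ep^{-1}|\nabla\phi|\big).
\]
By \eqref{eq:enlarge}, $\|H\|_{L^1}\le C\ep^{\theta-2}$. Suppose that $|x_{ij}|\le\ep$ and $|x_i-X_{t\to s}(z)|\le\ep$ at time $s$. Then $X_{s\to t}$ maps the segment from $x_i$ to $x_j$ into $\Bb(z,6\ep)$. So \eqref{eq:chain} gives
\[
|\nabla\phi_s(x_i)-\nabla\phi_s(x_j)|\le CH(z)|x_{ij}|.
\]
For each $i$, the set of such $z$ contains a ball of radius $\ep/3$. Averaging over it and applying Tonelli's theorem, we obtain
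\[
|\mathrm{Term}_3|\le C\ep^{-d}\int H(z)\int_I\Sigma_s\big(\Bb(X_{t\to s}(z),\ep)\big)\,ds\,dz.
\]

By \eqref{eq:boot} and Lemma \ref{lem:count}, Proposition \ref{prop:key} applies with $n:=C_1AN\ep^d$ to every curve $y(s)=X_{t\to s}(z)$. We have $\Lambda|I|\le1$, and $\Theta(n)\le C\Theta(N\ep^d)$ since $N\ep^d\geq4$. Hence the inner integral is at most
\[
C\ep^{d+2}\big[\delta^2+h\,\delta^{1-\gamma}\ep^\sigma\Theta(N\ep^d)\big],
\]
and therefore
\[
|\mathrm{Term}_3|\le C\big(\delta^2+c_0\delta^{1-\gamma}\big)\ep^\theta.
\]

\smallskip
\emph{Conclusion.} Altogether,
\[
\Df_\ep(\nu_t)\le\big[C_0+C(c_0+\delta^2+c_0\delta^{1-\gamma})\big]\ep^\theta.
\]
Choosing first $\delta$ and then $c_0$ small makes the bracket at most $2C_0=A/2$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If the set in \eqref{eq:S} is empty at time zero, then $\Sf(0)=1$ and all the assertions are trivial. Otherwise let $\ep_0$ belong to this set, and define
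\[
\ep_k:=B^k\ep_0,\qquad t_0:=0,\qquad t_{k+1}:=t_k+\frac{c_0}{L(\ep_k)}.
\]
We stop at the first index $k_*$ with $\ep_{k_*}>\frac12$.

By Lemma \ref{lem:step}, induction and the monotonicity of $\Df_\ep$ in $\ep$, we have $\Df_{\ep_{k+1}}(\nu_t)\le\ep_{k+1}^\theta$ for $t\in[t_k,t_{k+1}]\cap[0,T]$ and $k<k_*$. Recall also that $\Sf\le1$ always. So for each $t\in[0,T]$ there is $k\le k_*$ such that
\begin{equation}\label{eq:iter}
t_k\le t\qquad\text{and}\qquad\Sf(t)\le2B\ep_k.
\end{equation}
It remains to bound $\ep_k$ in terms of $t_k$ and to let $\ep_0\downarrow\Sf(0)$. In what follows, $0\le j<k_*$.

(i) Let $\lambda_j:=\ln(N\ep_j^3)\geq\ln8$. Then $L(\ep_j)\le2\lambda_j$, and so
\[
\ln\frac{\lambda_{j+1}}{\lambda_j}\le\frac{3\ln B}{\lambda_j}\le C(t_{j+1}-t_j).
\]
Summing gives $\lambda_k\le e^{Ct}\lambda_0$, that is, $N\ep_k^3\le(N\ep_0^3)^{e^{Ct}}$. With \eqref{eq:iter}, this proves (i).

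(ii) Here $L(\ep_j)\le C\ln N$. Hence $k\le Ct\ln N$, and $\ep_k\le N^{Ct}\ep_0$.

(iii) Let $\lambda_j:=\ln(B/\ep_j)$, so that $\lambda_{j+1}=\ln\ep_j^{-1}\geq\ln2$. Then $L(\ep_j)\le C\lambda_{j+1}$, and so
\[
\ln\frac{\lambda_j}{\lambda_{j+1}}\le\frac{\ln B}{\lambda_{j+1}}\le C(t_{j+1}-t_j).
\]
Summing gives $\lambda_k\geq e^{-Ct}\lambda_0$, whence $\ep_k\le B\ep_0^{e^{-Ct}}$.

(iv) Here $\sigma>0$, and $\Theta(n)\le Cn^\gamma$. So there is $\beta=\beta(d,\gamma)>0$ such that $L(\ep)\le C$ whenever $2N^{-1/d}\le\ep\le N^{\beta-1/d}$. Thus $t_{j+1}-t_j\geq c_1>0$ whenever $\ep_j\le N^{\beta-1/d}$.

If the constant in (iv) is large enough and $\ep_0\le2\Sf(0)$, the proviso in (iv) ensures that $\ep_j\le N^{\beta-1/d}$ for all $j\le t/c_1$. If $k$ exceeded $t/c_1$, we would therefore have $t_k\geq c_1(\lfloor t/c_1\rfloor+1)>t$, contradicting \eqref{eq:iter}. Hence $k\le t/c_1$ and $\ep_k\le B^{t/c_1}\ep_0$. \qed

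\subsection{Proof of Corollary \ref{cor:main}}
Choose $R_0$ so that $\Bb(0,R_0)$ contains the support of $\rho(t)$ for all $t$ in the interval considered. Almost surely, this ball also contains every $x_i^0$. For each fixed $\theta$, Lemma \ref{lem:iid} gives
\[
\Sf(0)\le N^{-1/d}(\ln N)^3
\]
with probability at least $1-N^{-10}$. We work on this event.

For (i), the density $\rho$ is bounded on $[0,T]$, so $u$ is log-Lipschitz uniformly in time. The inverse flow maps $X_t^{-1}$ are therefore uniformly H\"older continuous on bounded sets. By \eqref{eq:riccati}, $\rho\in L^\infty([0,T];C^{1-\theta})$ for every $\theta<1$ close enough to $1$. Fix such a $\theta$ with $\theta/3>1/3-\eta$. Theorem \ref{thm:main}(i) gives
\[
N\Sf(t)^3\le C(\ln N)^{9e^{CT}}\qquad\text{for }t\in[0,T].
\]
By \eqref{eq:compare}, for large $N$,
\[
W_1(\mu_N(t),\rho(t))\le CN^{-\theta/3}(\ln N)^{3e^{CT}}\le N^{-\frac13+\eta}.
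\]

For the remaining parts we take $\theta=1$. For (ii), apply Theorem \ref{thm:main}(ii) on $[0,T_*/2]$, and choose $T\le T_*/2$ with $CT<\frac1{12}$. Part (iii) follows from Theorem \ref{thm:main}(iii) with any $\alpha<\frac12e^{-CT}$. Part (iv) follows from Theorem \ref{thm:main}(iv), whose proviso holds on $[0,T]$ for large $N$. In each case we conclude by \eqref{eq:compare}. \qed

\begin{thebibliography}{99}
\bibitem{Aur} F. Aurenhammer, \emph{Power diagrams: properties, algorithms and applications}, SIAM J. Comput. 16 (1987).
\bibitem{BLL} A. L. Bertozzi, T. Laurent and F. L\'eger, \emph{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions}, Math. Models Methods Appl. Sci. 22 (2012), 1140005.
\bibitem{BCDP} G. A. Bonaschi, J. A. Carrillo, M. Di Francesco and M. A. Peletier, \emph{Equivalence of gradient flows and entropy solutions for singular nonlocal interaction equations in 1D}, ESAIM Control Optim. Calc. Var. 21 (2015).
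\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.
\bibitem{BJW} D. Bresch, P.-E. Jabin and Z. Wang, \emph{Mean field limit and quantitative estimates with singular attractive kernels}, Duke Math. J. 172 (2023).
\bibitem{CCH} J. A. Carrillo, Y.-P. Choi and M. Hauray, \emph{The derivation of swarming models: mean-field limit and Wasserstein distances}, in Collective Dynamics from Bacteria to Crowds, Springer, 2014.
\bibitem{CDFLS} J. A. Carrillo, M. Di Francesco, A. Figalli, T. Laurent and D. Slep\v{c}ev, \emph{Global-in-time weak measure solutions and finite-time aggregation for nonlocal interaction equations}, Duke Math. J. 156 (2011).
\bibitem{Del} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).
\bibitem{Due} M. Duerinckx, \emph{Mean-field limits for some Riesz interaction gradient flows}, SIAM J. Math. Anal. 48 (2016).
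\bibitem{FJ} N. Fournier and B. Jourdain, \emph{Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes}, Ann. Appl. Probab. 27 (2017).
\bibitem{Hauray} M. Hauray, \emph{Wasserstein distances for vortices approximation of Euler-type equations}, Math. Models Methods Appl. Sci. 19 (2009).
\bibitem{Jer} R. L. Jerrard, \emph{Lower bounds for generalized Ginzburg--Landau functionals}, SIAM J. Math. Anal. 30 (1999).
\bibitem{JQWZ} N. Jiang, Z. Qiao, J. Wu and J. Zhang, \emph{Quantitative mean-field limits for repulsive Coulomb flows at bounded density and Riesz weak--strong stability}, arXiv:2608.16655.
\bibitem{NRS} Q.-H. Nguyen, M. Rosenzweig and S. Serfaty, \emph{Mean-field limits of Riesz-type singular flows}, Ars Inven. Anal. (2022).
\bibitem{NS} Q.-H. Nguyen and S. Serfaty, preprint on singular mean-field limits by multiscale mollification, 2026.
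\bibitem{Pou} F. Poupaud, \emph{Diagonal defect measures, adhesion dynamics and Euler equation}, Methods Appl. Anal. 9 (2002).
\bibitem{R2d} M. Rosenzweig, \emph{Mean-field convergence of point vortices to the incompressible Euler equation with vorticity in $L^\infty$}, Arch. Ration. Mech. Anal. 243 (2022).
\bibitem{R3d} M. Rosenzweig, \emph{Mean-field convergence of systems of particles with Coulomb interactions in higher dimensions without regularity}, arXiv preprint, October 2020.
\bibitem{San} E. Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998).
\bibitem{Sch} S. Schochet, \emph{The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations 20 (1995).
\bibitem{Ser} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).
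\bibitem{Szn} A.-S. Sznitman, \emph{Topics in propagation of chaos}, Lecture Notes in Math. 1464, Springer, 1991.
\end{thebibliography}

\end{document}
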